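\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thA}{Theorem 5.2}
\newtheorem*{thB}{Corollary 5.4}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\cores}{cor}

\title{THE ASYMPTOTICALLY OPTIMAL CLASS BOUND FOR THE EXPONENT OF THE SCHUR MULTIPLIER}
\author{Claude}
\date{Autonomous unpublished manuscript}

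\begin{document}
\maketitle

\begin{abstract}
Let $n_p(c)$ be the least $n$ such that the exponent of $H_2(G,\Z)$ divides $p^n\exp(G)$ for every finite $p$-group $G$ of class at most $c$. Komma and Thomas proved that $n_p(c)\le\log_pc$. We prove that $n_p(c)=(1+o(1))\log_pc$ for every prime $p$. The lower bound comes from six-generator $p$-groups of class at most $c$ whose multipliers have exponent $c^{1-o(1)}\exp(G)$. We construct them by approximating a $p$-adic class function by characters of finite index subgroups of a surface group.
\end{abstract}

\section{Introduction}

Write $M(G)=H_2(G,\Z)$ for the Schur multiplier of a finite group $G$. Schur's exponent conjecture is the assertion
\begin{equation}\label{E1}
\tag{1} \exp(M(G))\mid\exp(G).
\end{equation}
For odd $p$, A.~E. Antony, P. Komma and V.~Z. Thomas \cite{AKT} proved \eqref{E1} for $p$-groups of class at most $p$. For class $c\ge p$ they showed that $\exp(M(G))$ divides $(\exp(G))^n$ with $n=1+\lceil\log_{p-1}\frac{c+1}{p+1}\rceil$. Z. Xing and S. Zheng \cite{XZ} recently extended the first result to class $2p-2$, and lowered $n$ to $1+\lceil\log_p\frac{c+1}{2p-1}\rceil$. Komma and Thomas \cite{KT} found a bound that is linear in $\exp(G)$:
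\begin{equation}\label{E2}
\tag{2} \exp(M(G))\mid p^{\lfloor\log_pc\rfloor}\exp(G).
\end{equation}
Thus the ratio $\exp(M(G))/\exp(G)$ never exceeds the class.

The conjecture itself is false. A.~J. Bayes, J. Kautsky and J.~W. Wamsley \cite{BKW} gave a counterexample for $p=2$, and M. Vaughan-Lee \cite{VL1,VL2} gave counterexamples for $p=3$ and $p=5$. In these examples the ratio equals $p$, and it was conjectured in \cite{AKT} and \cite{KT} that it is never larger. For the exterior square $G\wedge G$, a computation in \cite{VL2} gives the ratio $4$ for a $2$-group of class $12$.

We show that \eqref{E2} gives the true rate of growth. Our main result is proved in Section 5.

\begin{thA}
For every prime $p$ there is a constant $C$ with the following property. For all sufficiently large $c$ there is a six-generator finite $p$-group $G$, of class at most $c$ and exponent at most $c$, such that
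\[
\exp(M(G))\ \ge\ p^{\,L-C\sqrt{L\log L}}\,\exp(G),\qquad\text{where } L=\log_pc .
\]
\end{thA}

Let $n_p(c)$ be the least $n\ge 0$ such that $\exp(M(G))\mid p^n\exp(G)$ for all finite $p$-groups $G$ of class at most $c$. Together with \eqref{E2}, the theorem determines $n_p(c)$ asymptotically.

\begin{thB}
For every prime $p$, $\ \lim_{c\to\infty}n_p(c)/\log_pc=1$. The same holds with $G\wedge G$ in place of $M(G)$.
\end{thB}

The proof studies the $q$th power map of a central extension of a group of exponent $q$, as in \cite{PM} and \cite{VL2}. Composed with a character of the centre, this map is a class function $f$ with $f(g^n)=nf(g)$. We prescribe such a function and then look for a group. Section 2 contains the facts that we need about characters of finite index subgroups of a surface group. In Section 3 we construct the class function. In Section 4 we approximate it modulo a power $N$ of $p$, using only subgroups whose permutation modules have Loewy length $N^{1+o(1)}$. In Section 5 the precision $N$ becomes the ratio of the exponents, and the Loewy length bounds the class. The element of large order in $M(G)$ is the surface relator. This choice goes back to \cite{BKW} and \cite{VL1}, where the genus is two.

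\section{Preparatory Results}

Fix a prime $p$. We write ${}^xg=xgx^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$. The absolute value on $\Qp$ satisfies $|p|=1/p$, and $\|\cdot\|$ is the maximum norm. In particular $\|x\wedge y\|=\max_{i,j}|x_iy_j-x_jy_i|$ for $x,y\in\Qp^R$.

Let $F$ be free on $g_1,\dots,g_6$, let $z=[g_1,g_2][g_3,g_4][g_5,g_6]$, and let $\Gamma=F/\langle z\rangle^F$ be the surface group of genus three. A subgroup of $\Gamma$ is \emph{open} if it contains a normal subgroup of $\Gamma$ of $p$-power index. A normal subgroup of $p$-power index in an open subgroup is again open. For $U$ open and $g\in\Gamma$, let $o_U(g)$ be the least $m\ge1$ with $g^m\in U$. It is a power of $p$.

\begin{definition}\label{D:2.1}
\begin{itemize}
\item[$(i)$] A function $f$ from a group to $\Qp^R$ is \emph{homogeneous} if $f(g^n)=nf(g)$ for all $g$ and all $n\in\Z$.
\item[$(ii)$] A \emph{character} of an open subgroup $U$ is a homomorphism $\alpha:U\to\Zp$. We always extend it to a homogeneous function $\Gamma\to\Qp$, by setting $\alpha(g)=\alpha(g^m)/m$ for any $m\ge1$ with $g^m\in U$.
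\item[$(iii)$] For open subgroups $V\le U$, let $\ell(U:V)$ be the least $n$ such that the $n$th power of the augmentation ideal of $\Z U$ annihilates $\Fp[U/V]$. Put $\ell(U)=\ell(\Gamma:U)$.
\item[$(iv)$] $\cR(n)$ is the $\Zp$-module of finite sums of characters of open subgroups $U$ with $\ell(U)\le n$.
\end{itemize}
\end{definition}

\begin{lemma}\label{L:2.2}
Let $V,W\le U$ be open subgroups.
\begin{itemize}
\item[$(i)$] $\ell(U:V)\le[U:V]$.
\item[$(ii)$] If $W\le V$, then $\ell(U:V)\le\ell(U:W)\le\ell(U:V)\,\ell(V:W)$.
\item[$(iii)$] $\ell(U:V\cap W)\le\ell(U:V)+\ell(U:W)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part $(i)$ holds because $U$ acts on $U/V$ through a finite $p$-group. In $(ii)$, the module $\Fp[U/W]$ maps onto $\Fp[U/V]$. It is induced from $\Fp[V/W]$, so it has a filtration with $\ell(V:W)$ factors, each a direct sum of copies of $\Fp[U/V]$. For $(iii)$, embed $\Fp[U/(V\cap W)]$ in $\Fp[U/V]\otimes\Fp[U/W]$.
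\end{proof}

We use the theorem of Jennings \cite{J} in the following form.

\begin{theorem}\label{T:2.3}
Let $Q=Q_1\ge Q_2\ge\cdots$ be subgroups of a finite $p$-group with $[Q_i,Q_j]\le Q_{i+j}$ and $Q_i^p\le Q_{pi}$. Then the nilpotency index of the augmentation ideal of $\Fp Q$ is at most $1+(p-1)\sum_{m\ge1}\log_p|Q_m|$.
\end{theorem}

Indeed, Jennings' formula gives equality for the series of dimension subgroups, and the $m$th dimension subgroup is contained in $Q_m$.

Every open subgroup $U$ is the fundamental group of a closed oriented surface of genus at least three. Hence $H^1(U,\Fp)$ has dimension at least six, and each of its elements is the reduction of a character. For characters $\alpha,\beta$ of $U$, let $\langle\alpha,\beta\rangle_U\in\Zp$ be their cup product evaluated on the fundamental class. The following facts about an open subgroup $V\le U$ are standard (see \cite{B} for corestriction, cup products and duality).
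\begin{itemize}
\item[(S1)] $\langle\alpha,\beta\rangle_V=[U:V]\,\langle\alpha,\beta\rangle_U$ for characters $\alpha,\beta$ of $U$.
\item[(S2)] If $V\unlhd U$ and $\beta$ is a character of $V$, then its corestriction is the character $(\cores\beta)(g)=\sum_{x\in U/V}\beta({}^xg)$ of $U$. We have $\langle\alpha,\beta\rangle_V=\langle\alpha,\cores\beta\rangle_U$ for every character $\alpha$ of $U$.
\item[(S3)] Poincar\'e duality identifies $\cores:H^1(V,\Zp)\to H^1(U,\Zp)$ with the natural map $H_1(V,\Zp)\to H_1(U,\Zp)$.
\end{itemize}

\begin{lemma}\label{L:2.4}
Let $\alpha,\beta$ be characters of $V$ with $\langle\alpha,\beta\rangle_V\in p^r\Zp$, and put $V_d=\{g\in V:\beta(g)\in p^d\Zp\}$. There are characters $\alpha_d$ of $V_d$ for $0\le d\le r$, with $\alpha_0=\alpha$, such that the functions $\psi_d=p^d\alpha_d$ have the following properties for $g\in V$.
\begin{itemize}
\item[$(i)$] If $g\notin V_d$, then $\psi_d(g)=\psi_{d-1}(g)$.
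\item[$(ii)$] If $\beta(g)$ is a unit, then $\psi_d(g)=\alpha(g)$.
\item[$(iii)$] $|\psi_d(g)|\le\max(p^{-d},|\beta(g)|)$.
\end{itemize}
\end{lemma}

\begin{proof}
By hypothesis, the Poincar\'e dual of $\alpha$ lies in the kernel of $\beta:H_1(V,\Zp)\to\Z/p^r$. This kernel is the image of $H_1(V_r,\Zp)$. By (S3), $\alpha$ is the corestriction of a character $\alpha_r$ of $V_r$. Let $\alpha_d$ be the corestriction of $\alpha_r$ to $V_d$.

If $g\notin V_d$, then some power $y$ of $g$ lies in $V_{d-1}\setminus V_d$. The elements $1,y,\dots,y^{p-1}$ represent $V_{d-1}/V_d$, so (S2) gives $\alpha_{d-1}(y)=p\,\alpha_d(y)$. Now $(i)$ follows by homogeneity. If $|\beta(g)|=p^{-i}$ with $i<d$, then $(i)$ gives $\psi_d(g)=\psi_i(g)\in p^i\Zp$. If $g\in V_d$, then $\psi_d(g)\in p^d\Zp$. This proves $(ii)$ and $(iii)$.
\end{proof}

Fix an open subgroup $U$. For $j\ge0$, let $\cA_j$ be the set of homogeneous functions $\alpha:\Gamma\to\Qp$ for which there is an open subgroup $V\le U$ such that, with $s=p^{2j}$,
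\[
\alpha/s\text{ is a character of }V,\qquad g^s\in V\text{ for all }g\in U,\qquad \ell(U:V)\le s^3 .
\]
Such a function maps $U$ into $\Zp$. The characters of $U$ lie in $\cA_0$.

\begin{lemma}\label{L:2.5}
We have $\cA_j\subset\cA_{j+1}$. Given $\alpha,\beta\in\cA_j$, there is a function $\gamma$ such that $\gamma$ and $\beta+\gamma$ lie in $\cA_{j+1}$ and, for $g\in U$,
\[
\gamma(g)=0\ \text{ if $\beta(g)$ is a unit},\qquad \gamma(g)\equiv\alpha(g)\pmod p\ \text{ otherwise}.
\]
\end{lemma}

\begin{proof}
Put $s=p^{2j}$, and let $V$ be the intersection of the subgroups attached to $\alpha$ and $\beta$, so that $\ell(U:V)\le2s^3$. Choose $V'\unlhd V$ with $V/V'\cong\Fp^3$ on which $\alpha/s$ and $\beta/s$ vanish modulo $p$. Then $\alpha'=\alpha/(ps)$ and $\beta'=\beta/(ps)$ are characters of $V'$. By (S1),
\[
\langle\alpha',\beta'\rangle_{V'}=p\,\langle\alpha/s,\beta/s\rangle_V\in p\Zp .
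\]
Apply Lemma \ref{L:2.4} to $\alpha',\beta'$ with $r=1$, and put $\gamma=ps(\alpha'-\psi_1)$. For $g\in U$, the element $y=g^{ps}$ lies in $V'$, and we have $\alpha'(y)=\alpha(g)$, $\beta'(y)=\beta(g)$ and $\gamma(g)=\alpha'(y)-\psi_1(y)$. Parts $(ii)$ and $(iii)$ of that lemma give the stated values of $\gamma$.

Let $V''$ be the common kernel of $\alpha'$ and $\beta'$ modulo $p$ in $V'$. Then $\beta/(p^2s)$ and $\gamma/(p^2s)$ are characters of $V''$. Moreover $g^{p^2s}\in V''$ for all $g\in U$, and $\ell(U:V'')\le2s^3p^5\le(p^2s)^3$. Hence $\beta$, $\gamma$ and $\beta+\gamma$ lie in $\cA_{j+1}$.
\end{proof}

For $R\ge1$ put
\[
\sigma(R)=p^{\,2\lceil\log_2R\rceil+4}.
\]
This function is nondecreasing, is at least $pR$, and is bounded by a polynomial in $R$. Characters that are nonzero on powers of all elements outside a given subgroup occur in \cite{MP} and \cite{K}; compare also \cite{Sc}. The next result is of the same kind, but it also prescribes exact zeros.

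\begin{corollary}\label{C:2.6}
Let $\delta_1,\dots,\delta_R$ be characters of $U$, and put $s=\sigma(R)$. There are an open subgroup $V\le U$ with $\ell(U:V)\le s^3$ and a character $\beta$ of $V$ such that, for every $g\in U$, we have $g^s\in V$ and:
\begin{itemize}
\item[$(i)$] if one of $\delta_2(g),\dots,\delta_R(g)$ is a unit, then $\beta(g^s)$ is a unit;
\item[$(ii)$] if none of them is a unit but $\delta_1(g)$ is a unit, then $\beta(g)=0$.
\end{itemize}
\end{corollary}

\begin{proof}
In Lemma \ref{L:2.5}, the function $\beta+\gamma$ is a unit at $g\in U$ exactly when $\alpha$ or $\beta$ is. Put $j=\lceil\log_2R\rceil$. Combining functions in pairs for $j$ rounds, we obtain $A\in\cA_j$ which is a unit exactly where one of $\delta_2,\dots,\delta_R$ is. (Take $A=0$ if $R=1$.) Let $B\in\cA_{j+1}$ be the function $\gamma$ given by Lemma \ref{L:2.5} for the pair $(\delta_1,A)$, and let $E\in\cA_{j+2}$ be the one for the pair $(A,B)$. In case $(i)$ we have $B(g)=0$, so $E(g)$ is a unit. In case $(ii)$, $B(g)$ is a unit, so $E(g)=0$. Take $\beta=E/s$.
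\end{proof}

\section{Charts and a homogeneous class function}

We call $H:\Qp^R\to\Qp$ a \emph{Lipschitz form} if $H(tx)=tH(x)$ and $|H(x)-H(y)|\le\|x-y\|$ for all $t\in\Qp$ and all $x,y$. Lipschitz forms are closed under $\Zp$-linear combinations and under linear substitutions with coefficients in $\Zp$.

For $a\ge1$, call two nonzero vectors $x,y$ equivalent if $\|x-ty\|\le p^{-a}\|x\|$ for some $t\in\Qp$. There are finitely many equivalence classes, which we call \emph{$a$-cones}. Vectors in different $1$-cones satisfy $\|x-y\|=\max(\|x\|,\|y\|)$. Consequently, if $H$ is a Lipschitz form and $Y$ is a union of $1$-cones, then $H\one_Y$ is a Lipschitz form. An example is
\[
\tau(x,y)=\begin{cases}x&\text{if }|x|\le|y|,\\ 0&\text{otherwise.}\end{cases}
\]

\begin{definition}\label{D:3.1}
Let $K$ be a power of $p$. A \emph{chart of type $(R,K,n)$} is a pair $(U,D)$, where $U$ is open with $\ell(U)\le n$, and $D=(D_1,D_2,\dots)$ is a list of at most $R$ homogeneous functions $\Gamma\to\Qp$, such that:
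\begin{itemize}
\item[(C1)] for $x,y\in U$ we have $\|D(x)\|\le1$ and
\[
\|D(xy)-D(x)-D(y)\|\le p^{-1}\|D(x)\wedge D(y)\|;
\]
\item[(C2)] all but at most $20$ of the coordinates $D_i$ are characters of $U$;
\item[(C3)] $o_U(g)\le\max(K,\|D(g)\|)$ for all $g\in\Gamma$.
\end{itemize}
An element $g\in\Gamma$ is \emph{long} if $\|D(g)\|\ge K$.
\end{definition}

By (C1), $D$ is a homomorphism modulo $p$ on $U$, and $o_U(g)\ge\|D(g)\|$ for all $g$. So (C3) has two consequences. If $g$ is long, then $w=g^{o_U(g)}\in U$ satisfies $\|D(w)\|=1$. If $g$ is not long, then $g^K\in U$.

The conditions (C1)--(C3) are preserved if we permute the coordinates, append a character of $U$, or add a $\Zp$-multiple of a character coordinate to another coordinate. They are also preserved by the following rescaling.

\begin{lemma}\label{L:3.2}
Let $(U,D)$ be a chart of type $(R,K,n)$ and let $j,a\ge0$. Put
\[
D'=p^{-j}(D_1,\,p^{-a}D_2,\,p^{-a}D_3,\dots),\qquad U'=\{g\in U:\|D'(g)\|\le1\}.
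\]
Then $\ell(U:U')\le Rp^{j+a}$, and $(U',D')$ is a chart of type $(R,K,Rp^{j+a}n)$.
\end{lemma}

\begin{proof}
Passing from $D$ to $D'$ multiplies the left side of the displayed inequality in (C1) by at most $p^{j+a}$, and the right side by at least $p^{2j+a}$. So the inequality holds for $D'$, and $U'$ is a subgroup. Condition (C2) is clear, and (C3) follows from $o_{U'}(g)=\max(o_U(g),\|D'(g)\|)$.

Put $U_i=\{g\in U:\|D(g)\|\le p^{-i}\}$. The map $p^{-i}D$ modulo $p$ embeds $U_i/U_{i+1}$ in $\Fp^R$. Let $x\in U_i$ and $y\in U_k$. By (C1), the vector $\Delta=D(xy)-D(yx)$ has norm at most $p^{-(i+k+1)}$. We have $D(xy)\wedge D(yx)=\Delta\wedge D(yx)$, so (C1) applied to $xy$ and $(yx)^{-1}$ gives $\|D([x,y])\|\le\|\Delta\|$. Thus $[U_i,U_k]\le U_{i+k+1}$.

Put $b=j+a$. It follows that $Q=U/U_b$ is a finite $p$-group, and that the images $Q_m$ of the subgroups $U_{\lceil\log_pm\rceil}$ satisfy the hypothesis of Theorem \ref{T:2.3}. For $i<b$, the factor $U_i/U_{i+1}$ contributes to $|Q_m|$ exactly when $m\le p^i$. Since $U_b\le U'$, the subgroup $U'$ is open and
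\[
\ell(U:U')\le\ell(U:U_b)\le1+(p-1)R\sum_{i<b}p^i\le Rp^b. \qedhere
\]
\end{proof}

We now construct the class function. Let $e_1,\dots,e_6$ be the standard basis of $\Qp^6$, let $X=\Qp^6\oplus\Lambda^2\Qp^6$, and put $\zeta=e_1\wedge e_2+e_3\wedge e_4+e_5\wedge e_6$. The proof of the next lemma is an equivariant version of Ingleton's ultrametric Hahn--Banach argument \cite{I}.

\begin{lemma}\label{L:3.3}
There is a Lipschitz form $\Phi$ on $X$ such that
\[
\Phi(v,\ \omega+u\wedge v+t\zeta)=\Phi(v,\omega)+t\qquad\text{for all }(v,\omega)\in X,\ u\in\Zp^6,\ t\in\Qp .
\]
\end{lemma}

\begin{proof}
For $\rho\in\Qp^\times$, $u\in\Zp^6$ and $t\in\Qp$, consider the map
\[
\gamma(v,\omega)=(\rho v,\ \rho\omega+\rho\,u\wedge v+t\zeta).
\]
These maps form a group $\mathcal G$, which also acts on $\Qp$ by $\gamma y=\rho y+t$. In both actions $\gamma$ multiplies distances by $|\rho|$. It suffices to find an equivariant $1$-Lipschitz map $\Phi:X\to\Qp$.

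An alternating matrix congruent to $\zeta$ modulo $p$ has rank six, whereas $v_1\wedge v_2+v_3\wedge v_4$ has rank at most four. Therefore
\begin{equation}\label{eq:rank}
|t|\le\|t\zeta+v_1\wedge v_2+v_3\wedge v_4\|\qquad\text{for all }t\in\Qp,\ v_i\in\Qp^6 .
\end{equation}
Let $Y_0$ be the set of points $(0,v_1\wedge v_2+t\zeta)$, and give $\Phi$ the value $t$ at such a point. By \eqref{eq:rank} this is well defined and $1$-Lipschitz, and it is equivariant. By Zorn's lemma it has a maximal equivariant $1$-Lipschitz extension, defined on an invariant set $Y\supset Y_0$.

Suppose that $x=(v,\omega)\notin Y$. The closed balls with centre $\Phi(x')$ and radius $\|x-x'\|$, for $x'\in Y$, meet pairwise. They are therefore nested, and by compactness they have a common point $y$. We claim that $|\gamma y-y|\le\|\gamma x-x\|$ for all $\gamma\in\mathcal G$. For $\rho=1$ this is \eqref{eq:rank}. For $\rho\ne1$, put $x'=(0,(\rho\,u\wedge v+t\zeta)/(1-\rho))\in Y_0$. Then
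\[
\gamma x-x=(\rho-1)(x-x'),\qquad \gamma y-y=(\rho-1)(y-\Phi(x')),
\]
and the claim follows from the choice of $y$. Hence $\Phi(\gamma x)=\gamma y$ is a well-defined equivariant $1$-Lipschitz extension to $Y\cup\mathcal Gx$. This contradicts maximality, so $Y=X$.
\end{proof}

\begin{example}\label{Ex:3.4}
Make $\Z^6\oplus\Lambda^2\Z^6$ into a group by
\[
(v,\omega)(v',\omega')=(v+v',\ \omega+\omega'+v\wedge v').
\]
Let $\pi(g)=(v(g),\omega(g))$ be the homomorphism from $F$ to this group with $\pi(g_i)=(e_i,0)$. It is homogeneous, $\pi(z)=(0,2\zeta)$, and
\[
\pi({}^xg)=\bigl(v(g),\ \omega(g)+2v(x)\wedge v(g)\bigr).
\]
By Lemma \ref{L:3.3}, $\Phi\circ\pi$ is a class function on $F$.

Let $\theta(g)$ be the coefficient of $e_1\wedge e_2$ in $\omega(g)$, and put $\bar\pi(g)=(v(g),\,\omega(g)-\theta(g)\zeta)$. This function factors through $\Gamma$ and takes its values in a coordinate subspace of $X$ of dimension $20$. With $h_*=\Phi\circ\bar\pi:\Gamma\to\Zp$ we have
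\begin{equation}\label{eq:class}
\Phi\circ\pi=\theta+h_*\quad\text{on }F.
\end{equation}
The reduction of $\bar\pi$ modulo $p$ is a homomorphism from $\Gamma$ to a group of order $p^{20}$. Let $U$ be its kernel. We have
\[
\|\bar\pi(xy)-\bar\pi(x)-\bar\pi(y)\|\le\|v(x)\wedge v(y)\|\le\|\bar\pi(x)\wedge\bar\pi(y)\|,
\]
and $o_U(g)=p=\|\bar\pi(g)/p\|$ for $g\notin U$. Hence $(U,\bar\pi/p)$ is a chart of type $(20,1,p^{20})$, and $h_*=(p\Phi)\circ(\bar\pi/p)$.
\end{example}

\section{Approximation by characters of open subgroups}

Throughout this section $P=p^t$ is fixed, with $t\ge1$. An inequality such as $|\varepsilon|\le\eta$, for a function $\varepsilon$, is meant to hold at every element of $\Gamma$.

\begin{definition}\label{D:4.1}
Let $\cC(R,K,n)$ be the set of functions $H\circ D$, where $(U,D)$ is a chart of type $(R,K,n)$ and $H$ is a Lipschitz form such that $H(D(g))=0$ whenever $\|D(g)\|>P^2$.
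\end{definition}

These sets increase with $R$, $K$ and $n$, and their elements satisfy $|h|\le P^2$. Since $\|\bar\pi/p\|\le p$, Example \ref{Ex:3.4} shows that $h_*\in\cC(20,1,p^{20})$.

We first approximate a character that has been cut off outside the $1$-cone
\[
B_0=\{x\neq0:\ |x_1|>|x_i|\text{ for all }i\ge2\}.
\]
The point of the lemma is that the error term which costs a factor $p^d$ in Loewy length carries the coefficient $p^{d-1}$.

\begin{lemma}\label{L:4.2}
Let $(U,D)$ be a chart of type $(R,K,n)$ in which $\alpha=D_1$ is a character, and put $s=\sigma(R)$. Assume that $sK\le P$, and that $\|D(g)\|\le P^3$ whenever $D(g)\in B_0$. Then for every $r\ge0$,
\[
\alpha\cdot(\one_{B_0}\circ D)=\varphi+h_0+\sum_{d=1}^rp^{d-1}h_d+\varepsilon,
\]
where $\varphi\in\cR(s^4p^rn)$, $\ h_d\in\cC(R+3,\,sK,\,s^4p^dn)$ and $|\varepsilon|\le P^4p^{-r}$.
\end{lemma}

\begin{proof}
Let $Z=\{w\in U:D(w)\equiv(1,0,\dots,0)\bmod p\}$. A long element $g$ with $D(g)\in B_0$ has a power in $Z$. So if $Z$ is empty, the left side vanishes on all long elements. We can then take it as $h_0$ and let the other terms be zero. Assume from now on that $Z$ is not empty.

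Choose characters $\delta_i$ of $U$ with $\delta_i\equiv D_i\pmod p$ on $U$, adding zero characters if there are fewer than $R$ coordinates. Let $V$ and $\beta$ be given by Corollary \ref{C:2.6}. Replace $V$ by its intersection with $\{g\in U:\|D(g)/s\|\le1\}$. We still have $g^s\in V$ for all $g\in U$, and Lemmas \ref{L:2.2} and \ref{L:3.2} give $\ell(U:V)\le s^3+Rs\le s^4$.

We claim that $\langle\alpha,\beta\rangle_V=0$. Let $V^\circ$ be the normal core of $V$ in $U$. The set $Z$ is invariant under conjugation by $U$, and $\beta$ vanishes on it. By (S2), the corestriction of $\beta$ from $V^\circ$ to $U$ vanishes on $Z$. But $Z$ is a coset of a subgroup of finite index, so this corestriction is zero. Thus $\langle\alpha,\beta\rangle_{V^\circ}=0$ by (S2), and the claim follows from (S1).

Now take $V_d$, $\alpha_d$ and $\psi_d$ from Lemma \ref{L:2.4}. Note that $\ell(V_d)\le s^4p^dn$. Define homogeneous functions
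\[
T_{-1}=\alpha-\alpha\cdot(\one_{B_0}\circ D),\qquad T_d=\tau(\psi_d,\beta)\quad(0\le d\le r).
\]
Then
\begin{equation}\label{eq:tel}
\alpha\cdot(\one_{B_0}\circ D)=(\alpha-\psi_r)+\sum_{d=0}^r(T_d-T_{d-1})+(\psi_r-T_r).
\end{equation}
Let $g$ be long and put $w=g^{o_U(g)}$, so that $\|D(w)\|=1$. If $D(g)\in B_0$, then $\beta(w)=0$ by Corollary \ref{C:2.6}$(ii)$. Otherwise $\beta(w^s)$ is a unit, and $\psi_d(w^s)=\alpha(w^s)\in\Zp$ by Lemma \ref{L:2.4}$(ii)$. By homogeneity, for every long $g$ and $0\le d\le r$,
\begin{equation}\label{eq:long}
\begin{aligned}
T_d(g)&=T_{-1}(g)=0&&\text{if }D(g)\in B_0,\\
T_d(g)&=T_{-1}(g)=\psi_d(g)=\alpha(g)&&\text{if }D(g)\notin B_0.
\end{aligned}
\end{equation}
We treat the three parts of \eqref{eq:tel} in turn.

\emph{The first term.} The function $\varphi=\alpha-\psi_r$ is a character of $V_r$, so it lies in $\cR(s^4p^rn)$.

\emph{The last term.} Put $\varepsilon=\psi_r-T_r$. By \eqref{eq:long} it vanishes at every long $g$ with $D(g)\notin B_0$. Every other $g$ has $o_U(g)\le P^3$, so $y=g^{sP^3}\in V$. If $\varepsilon(y)\ne0$, then $\varepsilon(y)=\psi_r(y)$ and $|\psi_r(y)|>|\beta(y)|$. Lemma \ref{L:2.4}$(iii)$ then gives $|\varepsilon(y)|\le p^{-r}$. Hence $|\varepsilon(g)|\le sP^3p^{-r}\le P^4p^{-r}$.

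\emph{The middle terms.} Put $\alpha_{-1}=0$ and
\[
D^{(d)}=(D/s,\ \beta/p^d,\ \alpha_d,\ \alpha_{d-1}).
\]
The last three coordinates are characters of $V_d$. So $(V_d,D^{(d)})$ satisfies (C1) and (C2) by Lemma \ref{L:3.2}. We also have
\[
o_{V_d}(g)=\max\bigl(o_V(g),|\beta(g)/p^d|\bigr),\qquad o_V(g)\le s\,o_U(g)\le\max\bigl(sK,\|D(g)/s\|\bigr).
\]
Thus $(V_d,D^{(d)})$ is a chart of type $(R+3,sK,s^4p^dn)$. Put $h_0=T_0-T_{-1}$, and for $d\ge1$ put
\[
h_d=p^{1-d}(T_d-T_{d-1})=p\,\tau(\alpha_d,\ \beta/p^d)-\tau(\alpha_{d-1},\ p\cdot\beta/p^d).
\]
Each $h_d$, including $h_0$, is a Lipschitz form in $D^{(d)}$.

It remains to show that $h_d(g)=0$ when $\|D^{(d)}(g)\|>P^2$. If $g$ is long for $(U,D)$, this follows from \eqref{eq:long}. If not, then $y=g^{sK}$ lies in $V$. It does not lie in $V_d$, because $o_{V_d}(g)>P^2\ge sK$. Hence $d\ge1$, and $\psi_d(y)=\psi_{d-1}(y)$ by Lemma \ref{L:2.4}$(i)$. Therefore $h_d(y)=0$, and so $h_d(g)=0$.
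\end{proof}

To pass to a general Lipschitz form we use a homogeneous version of van der Put's expansion (see \cite{Sch}).

\begin{prop}\label{P:4.3}
Let $h\in\cC(R,K,n)$, put $s=\sigma(R+20)$, and assume that $sK\le P$. For every $m\ge0$ there is a finite decomposition
\[
h=\varphi+\sum_i\mu_ih_i+\varepsilon,
\]
where $\varphi\in\cR(s^5P^2p^mn)$, $\ 0\ne\mu_i\in P\Zp$, $\ h_i\in\cC(R+23,\,sK,\,s^5n/|\mu_i|)$ and $|\varepsilon|\le P^2p^{-m}$.
\end{prop}

\begin{proof}
For $m=0$ take $\varepsilon=h$. Let $m\ge1$, write $h=H\circ D$ as in Definition \ref{D:4.1}, and put $R'=R+20$. Note that $pR'\le s$. For each coordinate of $D$ that is not a character, append a character congruent to it modulo $p$ on $U$. We keep the notation $(U,D)$ for the new chart, which has type $(R',K,n)$. The condition $\|D(g)\|>P^2$ is unchanged, since in both charts it is equivalent to $o_U(g)>P^2$.

Let $Y$ be the set of nonzero vectors whose norm is attained at a character coordinate. It is a union of $1$-cones, and it contains $D(g)$ for every long $g$. So $H'=H-H\one_Y$ is a Lipschitz form, and $H'(D(g))=0$ when $\|D(g)\|>P$. By Lemma \ref{L:3.2},
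\[
H'\circ D=P\cdot H'\circ(D/P),\qquad H'\circ(D/P)\in\cC(R',K,R'Pn).
\]
This is a term $\mu_ih_i$ of the required kind. It remains to decompose $(H\one_Y)\circ D$.

On each $1$-cone in $Y$ choose a character coordinate $\xi$ with $|\xi(x)|=\|x\|$, and put $u=H/\xi$ there. Then $|u|\le1$, and $|u(x)-u(y)|\le p^{-a}$ whenever $x$ and $y$ lie in the same $a$-cone. Call a cone \emph{bad} if it contains a vector $D(g)$ of norm greater than $P^2$. For every $a\le m$ and every $a$-cone $B\subset Y$ choose a point $x_B\in B$, taking it to be such a vector if $B$ is bad. Thus $u(x_B)=0$ for bad $B$. Put
\[
b_B=u(x_B)\quad\text{if }a=1,\qquad b_B=u(x_B)-u(x_{B^+})\quad\text{if }a>1,
\]
where $B^+$ is the $(a-1)$-cone containing $B$. Then $b_B\in p^{a-1}\Zp$. If $B$ is bad, then so is $B^+$, and $b_B=0$.

At a point $x\in Y$, the sum
\[
\sum_{a=1}^m\ \sum_{a\text{-cones }B\subset Y}b_B\,\xi\,\one_B
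\]
telescopes to $u(x_B)\xi(x)$, where $B$ is the $m$-cone containing $x$. This differs from $H(x)$ by at most $p^{-m}\|x\|$. Both values are zero if $x=D(g)$ has norm greater than $P^2$. So, after composition with $D$, the sum differs from $H\one_Y$ by at most $P^2p^{-m}$.

Now fix an $a$-cone $B\subset Y$ that is not bad. Make $\xi$ the first coordinate, and subtract $\Zp$-multiples of it from the others so that $x_B$ lies on the first axis. Then $B$ consists of the nonzero $x$ with $|x_i|\le p^{-a}|x_1|$ for all $i\ge2$. By Lemma \ref{L:3.2},
\[
D'=P^{-1}(D_1,\ p^{1-a}D_2,\ p^{1-a}D_3,\dots)
\]
gives a chart of type $(R',K,n')$, where $n'=R'Pp^{a-1}n$. We have $D'(g)\in B_0$ if and only if $D(g)\in B$, and in that case $\|D'(g)\|=P\|D(g)\|\le P^3$. Moreover
\[
(b_B\,\xi\,\one_B)\circ D=b_BP\cdot D'_1\cdot(\one_{B_0}\circ D').
\]
Apply Lemma \ref{L:4.2} with $r=m+t+1-a$, and multiply the result by $b_BP$. The first term lies in $\cR(s^4p^rn')$, and $s^4p^rn'=s^4R'P^2p^mn\le s^5P^2p^mn$. The error is at most
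\[
p^{1-a}P^{-1}\cdot P^4p^{-r}=P^2p^{-m}.
\]
The coefficient $\mu$ of $h_d$ lies in $P\Zp$. If it is nonzero, then $1/|\mu|\ge Pp^{a-1}p^{d-1}$, and so
\[
s^4p^dn'\le pR's^4n/|\mu|\le s^5n/|\mu|.
\]
Summing over the finitely many cones and using the ultrametric inequality completes the proof.
\end{proof}

\begin{theorem}\label{T:4.4}
Let $J\ge1$ and assume that $\sigma(23J+20)^J\le P$. For every $h\in\cC(20,1,n)$ there is $\varphi\in\cR(nP^{J+7})$ with $|h-\varphi|\le P^{2-J}$.
\end{theorem}

\begin{proof}
Put $s=\sigma(23J+20)$. We show by induction on $i\le J$ that $h$ is the sum of an element of $\cR(nP^{J+7})$, a function bounded by $P^{2-J}$, and finitely many terms $\mu h'$ with
\[
0\ne\mu\in P^i\Zp,\qquad h'\in\cC(20+23i,\ s^i,\ s^{5i}n/|\mu|).
\]
This is clear for $i=0$. Let $i<J$ and consider one such term. If $|\mu|<P^{-J}$, then $|\mu h'|\le P^{2-J}$, and we move the term into the error. Otherwise apply Proposition \ref{P:4.3} to $h'$ with $p^m=P^J|\mu|$. This is allowed because $\sigma(40+23i)\le s$ and $s^{i+1}\le P$. After multiplication by $\mu$, the new error is at most $|\mu|P^2p^{-m}=P^{2-J}$. The new sum of characters lies in $\cR(nP^{J+7})$, since
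\[
s^5P^2p^m\cdot s^{5i}n/|\mu|=s^{5(i+1)}P^{J+2}n\le nP^{J+7}.
\]
The remaining terms have the form required for $i+1$. This completes the induction. For $i=J$, all the terms $\mu h'$ are bounded by $P^{2-J}$.
\end{proof}

\section{Optimal bounds in terms of the nilpotency class}

We now turn an approximation to the function $h_*$ of Example \ref{Ex:3.4} into a finite group.

\begin{prop}\label{P:5.1}
Let $N\le q$ be powers of $p$, and suppose that $\varphi\in\cR(q)$ satisfies $|h_*-\varphi|\le1/N$. Then there is a six-generator finite $p$-group $G$, of exponent dividing $q$ and class less than $6q(1+2\log_pq)$, such that $\exp(M(G))\ge qN/2$.
\end{prop}

\begin{proof}
Write $\varphi=\varphi_1+\dots+\varphi_k$, where $\varphi_i$ is a character of $U_i$ and $\ell(U_i)\le q$. Pull these functions and subgroups back to $F$, keeping the notation. Put $\varphi_0=\theta$ and $U_0=\{g\in F:v(g)\in q\Z^6\}$. For $x,y\in U_0$ we have $v(x)\wedge v(y)\equiv0\pmod{q^2}$, so $\varphi_0$ is a homomorphism modulo $qN$ on $U_0$.

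Let $W$ be the intersection of all conjugates of $U_0,\dots,U_k$. The homogeneous function $f=\theta+\varphi$ induces a homomorphism
\[
\lambda:W\longrightarrow\Zp/qN\Zp .
\]
Define
\[
S=\{w\in W:\ \lambda({}^xw)=\lambda(w)\text{ for all }x\in F\},\qquad G=F/S.
\]
The set $S$ is a normal subgroup of $F$, and $\lambda$ vanishes on $[F,S]$.

\emph{The exponent.} Let $g\in F$. For $i\ge1$, the element $g^q-1=(g-1)^q$ of $\Fp F$ annihilates $\Fp[F/U_i]$. Also $g^q$ lies in the normal subgroup $U_0$. Hence $g^q\in W$. By \eqref{eq:class}, $f$ is congruent modulo $N$ to the class function $\Phi\circ\pi$. Therefore
\[
f({}^x(g^q))-f(g^q)=q\bigl(f({}^xg)-f(g)\bigr)\in qN\Zp
\]
for all $x\in F$. Thus $g^q\in S$.

\emph{The class.} Let $I$ be the augmentation ideal of $\Z F$, and put $m=6q$ and $\kappa=\log_p(qN)$. The ideal $I^m$ annihilates $\Fp[F/U_i]$ for every $i\ge0$; for $i=0$ this holds because $F/U_0\cong(\Z/q)^6$. Since $\gamma_m(F)\subset1+I^m$, we obtain $\gamma_m(F)\le W$.

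The element of $\operatorname{Hom}(W,\Z/qN)$ induced by $\varphi_i$ is fixed by $U_i$. The $F$-module that it generates is thus a quotient of $(\Z/qN)[F/U_i]$, and is annihilated by $I^{m\kappa}$. Hence $I^{m\kappa}$ annihilates $\lambda$. This means that $\lambda$ vanishes on the subgroup obtained from $W$ by taking commutators with $F$ a total of $m\kappa$ times. In particular, $\lambda$ vanishes on the normal subgroup $\gamma_{m(\kappa+1)}(F)$, which therefore lies in $S$. So the class of $G$ is less than $m(\kappa+1)\le6q(1+2\log_pq)$. Being finitely generated, nilpotent and of exponent dividing $q$, the group $G$ is a finite $p$-group.

\emph{The multiplier.} Every conjugate of $z$ is trivial in $\Gamma$ and has image $(0,2\zeta)$ under $\pi$. Hence $z\in W$ and $\lambda({}^xz)=2$ for all $x\in F$. Thus $z\in S\cap\gamma_2(F)$. By Hopf's formula, $M(G)=(S\cap\gamma_2(F))/[F,S]$. So $\lambda$ induces a homomorphism $M(G)\to\Z/qN$ whose image contains $2$, and $\exp(M(G))\ge qN/2$.
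\end{proof}

\begin{theorem}\label{T:5.2}
For every prime $p$ there is a constant $C$ with the following property. For all sufficiently large $c$ there is a six-generator finite $p$-group $G$, of class at most $c$ and exponent at most $c$, such that
\[
\exp(M(G))\ \ge\ p^{\,L-C\sqrt{L\log L}}\,\exp(G),\qquad\text{where } L=\log_pc .
\]
\end{theorem}

\begin{proof}
Put
\[
s=\sigma(23\lceil L\rceil+20),\qquad t=\Bigl\lceil\sqrt{L\log_ps}\,\Bigr\rceil,\qquad P=p^t,\qquad J=\lfloor L/t\rfloor-9 .
\]
Since $\log_ps=O(\log L)$, we have $t=O(\sqrt{L\log L})$, and $J\ge3$ for large $c$. Also $J\le L$ and $J\log_ps\le(L/t)\log_ps\le t$. Hence $\sigma(23J+20)^J\le s^J\le P$.

Apply Theorem \ref{T:4.4} to $h_*\in\cC(20,1,p^{20})$. It shows that the hypothesis of Proposition \ref{P:5.1} holds with
\[
N=P^{J-2}\ge p^{L-12t},\qquad q=p^{20}P^{J+7}\le p^{20}c/P^2 .
\]
As $P\ge p^{\sqrt L}$, we have $6q(1+2\log_pq)\le c$ for large $c$. So the resulting group $G$ has class and exponent at most $c$, and
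\[
\frac{\exp(M(G))}{\exp(G)}\ \ge\ \frac N2\ \ge\ p^{\,L-12t-1}. \qedhere
\]
\end{proof}

The matching upper bound is \cite[Theorem 3.1]{KT}.

\begin{theorem}[Komma and Thomas]\label{T:5.3}
Let $p$ be a prime and let $H$ be a finite $p$-group of class $d\ge2$. Then $\exp(\gamma_2(H))\mid p^{\lceil\log_pd\rceil-1}\exp(H/Z(H))$.
\end{theorem}

\begin{corollary}\label{C:5.4}
For every prime $p$, $\ \lim_{c\to\infty}n_p(c)/\log_pc=1$. The same holds with $G\wedge G$ in place of $M(G)$.
\end{corollary}

\begin{proof}
Let $G$ have class at most $c$, and let $H$ be a Schur cover of $G$. Then $H$ has class at most $c+1$, $\exp(H/Z(H))$ divides $\exp(G)$, and $M(G)\le\gamma_2(H)\cong G\wedge G$. Since $\lceil\log_p(c+1)\rceil-1=\lfloor\log_pc\rfloor$, Theorem \ref{T:5.3} gives the upper bound in both cases. Theorem \ref{T:5.2} gives the lower bound in both cases.
\end{proof}

Schur covers of the groups in Theorem \ref{T:5.2} also show that Theorem \ref{T:5.3} is asymptotically optimal. For no $\epsilon>0$ can its exponent $\lceil\log_pd\rceil-1$ be lowered to $(1-\epsilon)\log_pd+O(1)$.

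The following table compares results on the largest value of $\exp(M(G))/\exp(G)$ for $p$-groups of class at most $c$.

\begin{center}
\textbf{Table I}\\[4pt]
\begin{tabular}{|l|l|l|}
\hline
Source & Range & Largest ratio\\ \hline
Antony, Komma, Thomas \cite{AKT} & $p$ odd, $c\le p$ & $1$\\ \hline
Xing, Zheng \cite{XZ} & $p$ odd, $c\le2p-2$ & $1$\\ \hline
Bayes, Kautsky, Wamsley \cite{BKW} & $p=2$, $c\ge4$ & at least $2$\\ \hline
Vaughan-Lee \cite{VL1} & $p=3,5$, $c\ge9$ & at least $p$\\ \hline
Komma, Thomas \cite{KT} & all $p$ and $c$ & at most $c$\\ \hline
Theorem \ref{T:5.2} & all $p$, $c\to\infty$ & at least $c^{1-o(1)}$\\ \hline
\end{tabular}
\end{center}

Our argument leaves a gap of $O(\sqrt{\log c\,\log\log c})$ between the upper and lower bounds for $n_p(c)$. We have not been able to decide whether this gap can be reduced to a constant.

\begin{question}
For a fixed prime $p$, is $\log_pc-n_p(c)$ bounded as $c\to\infty$?
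\end{question}

\end{document}
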